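\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[paper=a4paper,left=28mm,right=22mm,top=25mm,bottom=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\EE}{\mathcal{E}}
\def\eps{\varepsilon}
\def\a{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\ka{\kappa}
\def\La{\Lambda}
\def\la{\lambda}
\def\si{\sigma}
\numberwithin{equation}{section}

\begin{document}

\title[The Differencing Algorithm]{The Karmarkar--Karp Differencing Algorithm: the Exact Order of the Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the differencing algorithm for number partitioning, the two largest numbers of a list are repeatedly replaced by their difference. Let $L_n$ be the last remaining number when the list consists of $n$ independent uniform variables. We determine all positive moments of $L_n$ up to constant factors. In particular
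\[
\E[L_n]\asymp\frac{(\log n)^{\pi^2/12-1}}{n\,F(e^{\ga}n)},\qquad F(x)=\sum_{j\ge0}\frac{x^j}{j!\,2^{j(j-1)/2}},
\]
where $\ga$ is Euler's constant. We prove that $\log(L_n/\E[L_n])$ is tight, so that the output has a single scale, as Boettcher and Mertens observed in simulations. That scale is smaller, by a factor $n^{\ga/\log2+o(1)}$, than the one given by their Fibonacci model. The proofs rest on a nonlinear recurrence for a Laplace transform, whose solution we bound both ways by explicit solutions. The recurrence does not preserve order, and the comparison is made through a recursive inequality for a weighted Hellinger distance.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the largest differencing method of Karmarkar and Karp \cite{KK}, the benchmark polynomial-time algorithm for splitting a list of numbers into two parts with nearly equal sums. Yakir \cite{Yak} showed that its expected error on random input is $n^{-\Theta(\log n)}$. We find the error up to a constant factor, both in expectation and in probability.

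Our starting point is the method used by Aldous and Pittel \cite{AP} for the critical beta-splitting tree. They trap the solution of an intractable recurrence between explicit functions that satisfy the corresponding recursive inequalities. Their recurrences have positive coefficients, so the trapping follows by induction. Ours is not monotone, and most of the work goes into a substitute for that induction.

\subsection{The model}
Start with $n$ independent numbers, uniform on $[0,1]$. Remove the two largest, insert their difference, and repeat until one number $L_n$ is left. Each step commits two numbers to opposite sides of a partition, and $L_n$ is the difference between the two sums in the resulting partition of the input.

We call the steps that take the length of the list from $n_q:=n2^{-q}$ to $n_{q+1}$ \emph{round} $q$.

\subsection{Outline of results}
Logarithms are natural, $\ga$ is Euler's constant, and $a_n\asymp b_n$ means that $a_n/b_n$ stays between two positive constants. Put
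\[
F(x)=\sum_{j\ge0}\frac{x^j}{j!\,2^{j(j-1)/2}},\qquad \ell_n=\frac{(\log n)^{\pi^2/12-1}}{n\,F(e^{\ga}n)}.
\]

\begin{theorem}\label{thmA}
For each fixed $b>0$ we have $\E[L_n^b]\asymp\ell_n^{\,b}$.
\end{theorem}

\begin{theorem}\label{thmB}
The sequence $\log(L_n/\ell_n)$ is tight. Every subsequential limit in distribution of $L_n/\E[L_n]$ is the product of a standard exponential variable and an independent, strictly positive variable of mean $1$.
\end{theorem}

Expanding $F$ gives the following.

\begin{corollary}\label{corC}
\[
-\log\E[L_n]=\tfrac{1}{2\log2}\log^2\tfrac{n}{\log n}
+\Bigl(\tfrac32+\tfrac{1+\ga+\log\log2}{\log2}\Bigr)\log n
-\Bigl(\tfrac{\pi^2}{12}+\tfrac{\ga+\log\log2}{\log2}\Bigr)\log\log n+O(1).
\]
The same formula holds for $-\log L_n$, with a remainder bounded in probability.
\end{corollary}

In section \ref{sec:rec} we derive the recurrence, and in section \ref{sec:exact} we exhibit two families of exact solutions. Sections \ref{sec:box}--\ref{sec:comp} establish two comparison principles. In sections \ref{sec:early} and \ref{sec:late} we use the second family as upper bounds, in order to show that the algorithm follows the first family very closely in a certain part of each round. The theorems are deduced in section \ref{sec:end}.

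\subsection{Motivation and background}
The optimal partition has discrepancy of order $\sqrt n\,2^{-n}$ \cite{KKLO}, far below $L_n$. This gap has made number partitioning a test case for average-case hardness, see \cite{GK}. Lueker \cite{Lue} analyzed a simpler differencing method by means of exponential spacings, and Yakir \cite{Yak} extended that device to the present algorithm.

The closest earlier work is the non-rigorous study by Boettcher and Mertens \cite{BM}. Their simulations indicated that the law of $L_n$ is governed by a single scale, which is what Theorem \ref{thmB} establishes. To identify the scale, they simplified the dynamics to the Fibonacci-like recursion $f_n=f_{n-1}+f_{\lfloor n/2\rfloor}$, with $1/(nf_n)$ in the role of $\E[L_n]$, and argued that the algorithm has a similar asymptotic expansion. By Mahler's theorem \cite{Mah} (see also \cite{dB}), $f_n\asymp F(n)$. So their model gives the correct terms of orders $\log^2n$ and $\log n\log\log n$, but it overestimates the discrepancy by $n^{\ga/\log2+o(1)}$, where $\ga/\log 2\approx0.83$.

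Two ideas are borrowed from the theory of conservation laws. Measuring the distance to a smooth solution by a relative entropy is due to Dafermos \cite{Daf} and DiPerna \cite{DiP}. Obtaining a one-sided comparison by multiplying an entropy inequality by a function of the primitive of the solution is the idea of De Lellis, Otto and Westdickenberg \cite{DOW}. We use no theorem from those papers.

\section{The proofs}

Let $\Sigma_1<\dots<\Sigma_{n+1}$ be the partial sums of independent standard exponentials. Run on $\Sigma_1,\dots,\Sigma_n$, the algorithm returns $\Sigma_{n+1}L_n$, and the two factors are independent. \emph{Step $j$} is the step applied to the list of length $j$, so $j=n,n-1,\dots,2$. Number the gaps of the list from the top, the $j$-th gap being the smallest number itself.

We use the following consequence of the lack of memory (\cite{Yak}; see \cite[Section 3]{BM}). Given the ranks at which the earlier differences were inserted, the gaps are independent exponentials, with rates $\la_1\le\dots\le\la_j$ say. Initially all rates are $1$. If the new difference falls into gap $i\ge3$, the rates become
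\[
(\la_3,\dots,\la_i,\ \la_i+\la_1,\dots,\la_j+\la_1).
\]
With probability $\prod_{i\ge3}\la_i/(\la_i+\la_1)$ it goes on top, and the rates become $(\la_1,\la_3+\la_1,\dots,\la_j+\la_1)$.

Write $\La_j$ for the value of $\la_1$ at step $j$, so that $1=\La_n\le\dots\le\La_2$. Throughout, $Y$ denotes an independent standard exponential. Then
\begin{equation}\label{out}
\Sigma_{n+1}L_n\overset d=Y/\La_2 .
\end{equation}
Given the earlier ranks, the top gap is independent of the $j-2$ numbers that stay in the list. So the law of $(\La_j)$ does not change if, at step $j$, we insert $X_j=E_j/\La_j$ instead of the difference, where the $E_j$ are fresh standard exponentials. We work with this version. Define
\[
m(u)=\#\{j:\La_j>e^u\},\qquad M(x)=\sum_{j=2}^n\bigl(1-e^{-\La_jx}\bigr),
\]
and for any function $R$ write $\widehat R(u)=\E[R(u+Y)]$, the average being over $Y$ only. Thus $\widehat m(u)=\sum_j(1-e^u/\La_j)_+$. The letter $C$ denotes constants that may change from line to line.

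\subsection{The recurrence}\label{sec:rec}

\begin{proposition}\label{rec}
Fix a real number $A$, and let $\mu_0\le n$ exceed a suitable absolute constant. The following hold on an event $G(\mu_0)$ of probability at least $1-\exp(-\mu_0^{1/20})$. First, $m(0)\le n/2+n^{0.6}$. Second, if $\mu_0\le\mu\le n$ and $m(u)\le\mu$, then
\begin{equation}\label{E1}
\sum_{j:\,\La_j\le e^u}\La_j\le2\mu e^u .
\end{equation}
If in addition $u\ge\frac12\log\mu$ and $|u-A|\le\mu$, then
\begin{equation}\label{E2}
\Bigl|\,2\widehat m(u)-\sup_{x>0}\bigl[M(x)-e^ux\bigr]\Bigr|\le\mu^{0.9}.
\end{equation}
\end{proposition}

\begin{proof}
The estimates below have room to spare, so it suffices to treat each integer $\mu$, discarding events of probability $O(\exp(-\mu^{0.09}))$. Put $\Delta=\mu^{0.6}$.

{\bf (i)} Give $X_j$ the weight $\La_j$, give $\Sigma_n$ the weight $1$, and give the other $\Sigma_i$ the weight $0$. Let $\Omega_j$ be the total weight removed before step $j$. Call step $j$ \emph{exceptional} if the largest number in its list is $X_{j+1}$. By induction, at step $j$,
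\[
\la_i=\Omega_j+\text{the weight of the $i$ largest numbers},
\]
except that $\la_1=\La_{j+1}$ at an exceptional step. In particular
\begin{equation}\label{total}
\La_j\le\la_j=1+\sum_{i>j}\La_i .
\end{equation}
No weight created before step $j$ exceeds $\La_j$. So if step $j$ is the $l$-th in a run of exceptional steps ($l=0$ if it is not exceptional), then $\la_i\le(2l+1+i)\La_j$. Given the ranks so far, the next step is therefore exceptional with probability at most $(2l+4)/(2l+2+j)$.

Hence a run starting at a large $j$ reaches length $j^{1/4}$ with probability at most $2^{-j^{1/4}}$. Until such a run occurs, a step $j\ge\mu^{0.4}$ is exceptional with conditional probability $O(j^{-3/4})$. By the exponential Markov inequality, we may assume that at most $\sqrt\mu$ of the steps $j\le20\mu$ are exceptional. The bound on $\la_j$ at $j=m(u)+2$ now gives \eqref{E1}.

We may also assume that $E_j\le\mu^{0.1}$ for $j\le20\mu$, and that at most $\Delta$ of the $\Sigma_i$ are below $33\sqrt\mu$. For $\mu=n$ this implies that the steps $j\ge n/2+n^{0.6}$ remove only original numbers, which gives the bound on $m(0)$.

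{\bf (ii)} Let $M^*(x)=\#\{j:X_j\le x\}$ and $W^*(x)=\sum_j\La_j\mathbf 1\{X_j>x\}$. With $y=\La_jx$, the variables $\mathbf 1\{E_j\le y\}$ and $y\mathbf 1\{E_j>y\}$ have conditional means $1-e^{-y}$ and $ye^{-y}$. After centering, their conditional moment generating functions at $|\theta|\le\frac12$ are at most $\exp(C\theta^2(1-e^{-y}))$. Use the resulting supermartingales with $\theta=\pm\mu^{-1/2}$, and a union bound. We may then assume that
\[
|M^*(x)-M(x)|\le\Delta,\qquad x\,|W^*(x)-M'(x)|\le\Delta
\]
for all $x$ such that $\mu\log x\in\mathbb Z$, $|\log x+A|\le3\mu$ and $M(x)\le17\mu$.

{\bf (iii)} Take such an $x$, with $x\le33\sqrt\mu$. Let $J$ be the length of the list at the first time that at most one number exceeds $x$. The steps $j>J$ remove only numbers above $x$, so $J\le M^*(x)+\Delta+1\le20\mu$. If $3\le j\le J$ and $X_j>x$, then step $j-1$ is exceptional. So there are at most $\sqrt\mu+1$ indices $j\le J$ with $X_j>x$, and each has $\La_jx\le\mu^{0.1}$. It follows that
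\[
M^*(x)=2J+O(\Delta),\qquad \La_{J+1}\le\Omega_J\le1+W^*(x),
\]
and that $\La_j\ge\Omega_j\ge W^*(x)-2\Delta/x$ at every non-exceptional step $j<J$. Therefore
\begin{equation}\label{pair}
\begin{aligned}
\La_j&\le M'(x)+C\Delta/x&&\text{if }j\ge M(x)/2+C\Delta,\\
\La_j&\ge M'(x)-C\Delta/x&&\text{if }j\le M(x)/2-C\Delta.
\end{aligned}
\end{equation}
By concavity of $M$, this pair of inequalities extends from the grid to all $x\le32\sqrt\mu$ with $|\log x+A|\le2\mu$ and $M(x)\le16\mu$.

{\bf (iv)} Let $w=e^u$. Suppose that $\La_j\le w'$ for some $j\le\mu+2$. By \eqref{E1}, $M(x)\le j$ at $x=1/(2\mu w')$. Since $M'(x)\le M(x)/x$, \eqref{pair} gives $\La_{j'}\le C\mu^2w'$ for $j'\ge j/2+C\Delta$. Starting with $w'=w$ and iterating $O(\log\mu)$ times, we find that $M(x_-)\le C\Delta$ at $x_-=w^{-1}\exp(-C\log^2\mu)$.

Let $x_+$ be the largest $x\le32\mu/w$ with $M(x)\le16\mu$. Put $i=M(x)/2$ and $\la(i)=M'(x)$. Then
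\[
\sup_x[M(x)-wx]=\int(M'(x)-w)_+\,dx=2\int(1-w/\la(i))_+\,di .
\]
Within $[x_-,x_+]$, the values of $i$ with $xM'(x)<\mu^{0.8}$ have measure $O(\mu^{0.8}\log^2\mu)$. For the other values, \eqref{pair} bounds the $\La_j$ both ways by $(1+O(\mu^{-0.2}))\la(i)$, after a shift of the index by $O(\Delta)$. So, for indices up to $M(x_+)/2$, the last integral and the sum $\widehat m(u)$ differ by $O(\mu^{0.8}\log^2\mu)$.

Larger indices contribute $O(\Delta)$ to either. Indeed, if $x_+=32\mu/w$, then $M'(x_+)\le w/2$ and \eqref{pair} applies. If $M(x_+)=16\mu$, then $\La_j\le w/2$ for $j\ge6\mu$ by \eqref{E1}, and the comparison just made gives $\la(8\mu)\le w$.
\end{proof}

\subsection{Exact solutions and crude bounds}\label{sec:exact}
Let $k_1(\xi)=\exp(\xi-e^\xi)$ and $k_2(\xi)=\exp(2\xi-e^\xi)$. These are probability densities with means $-\ga$ and $1-\ga$, and $k_2=k_1-k_1'$. For a nondecreasing, nonconstant $R$, put
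\begin{gather*}
N(v)=\E[R(v+\log Y)],\\
\si(v)=N'(v)=\int k_1(u-v)\,dR(u),\qquad \tau(v)=\si(v)+\si'(v)=\int k_2(u-v)\,dR(u).
\end{gather*}
The map $v\mapsto v+\log\si(v)$ has derivative $\tau/\si>0$. Define $\TT R$ by
\[
\TT R\bigl(v+\log\si(v)\bigr)=N(v),
\]
extended by a constant to the right of the range of that map. Then $\TT R$ has density $\si^2/\tau$. If $dR$ has compact support, then
\begin{equation}\label{leg}
\widehat{\TT R}(u)=\inf_v\bigl[N(v)+e^{u-v}\bigr],
\end{equation}
since both sides are bounded solutions of $\phi-\phi'=\TT R$. For $R=-m$ we have $N(v)=-M(e^{-v})$. So \eqref{E2} is a smoothed form of the recurrence $-2m\approx\TT(-m)$.

The smoothing is easy to remove. If $R_1,R_2$ are nondecreasing and $|\widehat R_1-\widehat R_2|\le\delta$ on $[u-h,u+h]$, with $h\le1$, then
\begin{equation}\label{levy}
R_2(u-h)-C\delta/h\le R_1(u)\le R_2(u+h)+C\delta/h,
\end{equation}
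because $\widehat R(u)-e^{-h}\widehat R(u+h)=\int_0^hR(u+y)e^{-y}dy$.

Call $\bar R$ \emph{pure} if its density $\bar\rho$ is a positive multiple of $e^{\a u}$, with $\a>-1$. Then $\bar\si=\Gamma(1+\a)\bar\rho$ and $\bar\tau=(1+\a)\bar\si$, and $\TT\bar R$ is pure with exponent $\a/(1+\a)$. This gives two families of exact solutions of $-2m^{\rm new}=\TT(-m)$. The first is
\begin{equation}\label{fam1}
\begin{gathered}
n_q\bigl(1-\bar z_q(u)\bigr),\qquad \bar z_q(u)=e^{(u-A_q)/q},\\
A_1=\log n,\qquad A_{q+1}=A_q+\log\tfrac{n_q}{q}-q\log\Gamma\bigl(1+\tfrac1q\bigr),
\end{gathered}
\end{equation}
where one iteration takes $q$ to $q+1$. The second is
\begin{equation}\label{fam2}
\bar m(u)=m_0\bigl(1+e^{(U-u)/p}\bigr),
\end{equation}
where one iteration takes $(p,m_0,U)$ to $\bigl(p-1,\ m_0/2,\ U+\log\frac{m_0}p+p\log\Gamma(1-\frac1p)\bigr)$.

Let $r$ be the largest integer with $r2^r\le n$. Our aim is to show that $\log\La_2=A_r+O(1)$ in probability. We take $A=A_r$ in Proposition \ref{rec}, and note that $A_r=O(r^2)$. Until section \ref{sec:end} we work on $G(2^{k_0/2})$, where $k_*\le k_0\le r/2$ and $k_*$ is a large absolute constant. The argument on this event is deterministic. We fix a small absolute constant $c>0$, specified in section \ref{sec:ineq}, and write
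\[
z_q(u)=1-m(u)/n_q .
\]

Within the range of Proposition \ref{rec}, the bound $m(u)\le\mu$ implies, for $d>0$,
\begin{align}
m(u-\log\mu+2\log\log\mu)&\le(2+2/\log\mu)\,\mu,\label{back}\\
m(u+\log(2\mu)+d)&\le\frac{\mu+\mu^{0.9}}{2(1-e^{-d})}.\label{forw}
\end{align}
For \eqref{back}, take $x=e^{-u}\mu/\log\mu$ in \eqref{E2}. For \eqref{forw}, note that $M(x)\le\mu+2\mu e^ux$ by \eqref{E1}, apply \eqref{E2} at $u'=u+\log(2\mu)$, and use $\widehat m(u')\ge(1-e^{-d})m(u'+d)$.

\begin{lemma}\label{crude}
{\bf (i)} $|z_1(u)-\bar z_1(u)|\le Cn^{-1/20}$ for $1\le e^u\le n/5$.

{\bf (ii)} $z_q\le e^2\bar z_q+Cn_q^{-1/20}$ everywhere, for $1\le q\le3r/4$.

{\bf (iii)} If $1\le q\le4r^{1-c}$ and $u\ge\sum_{1\le i<q}\bigl(\log(4n_i)+r^{c/2}\bigr)$, then $z_q(u)\ge-\exp(-r^{c/3})$. In particular this holds for $u\ge A_q-r/2$.
\end{lemma}

\begin{proof}
{\bf (i)} Taking $x=\log n$ in \eqref{E2} shows that at least $n/2-n^{0.9}$ rates exceed $\sqrt n$. At least $n/2-n^{0.6}-1$ rates equal $1$. So $M(x)\le n-\frac n2e^{-x}+O(n^{0.9})$, with a matching lower bound for $x\ge\log2$. By \eqref{E2}, for $\sqrt n\le e^u\le n/4$ the function $2\widehat m$ agrees within $O(n^{0.9})$ with the smoothing of $n-\min(e^u,n/2)$. Apply \eqref{levy} with $h=n^{-1/20}$, and use monotonicity for $1\le e^u\le2\sqrt n$.

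{\bf (ii)} We show that $z_q(u)\le\bar z_q(u+2q)+\eps_q$, where $\eps_1=Cn^{-1/20}$ and $\eps_{q+1}=\eps_q+n_q^{-0.1}$. The case $q=1$ follows from (i). The claim for $q+1$ is trivial unless \eqref{E2} applies at $u$ with $\mu=n_q$. The right side of \eqref{leg} is monotone in $R$, so in that case
\[
z_{q+1}(u)\le\widehat z_{q+1}(u)\le\bigl(1+\tfrac1q\bigr)\bar z_{q+1}(u+2q)+\eps_{q+1}\le\bar z_{q+1}(u+2q+2)+\eps_{q+1}.
\]

{\bf (iii)} Iterate \eqref{forw} from $u=0$, with $d=r^{c/2}$. The sum in the statement is $A_q-\log n+o(r)$, and $\log n\sim r\log2$.
\end{proof}

\noindent{\bf Note.} Part (ii) is a direct use of recursive inequalities in the manner of \cite{AP}. It loses a constant factor in the rates in every round, because only $\widehat{\TT R}$, and not $\TT R$, is monotone in $R$. The next three sections remove this loss.

\subsection{Large densities are rare}\label{sec:box}
Let $B$ be a constant and $S$ a large parameter. Write $I[d]$ for the $d$-neighbourhood of a set $I$. A \emph{box} consists of intervals $I_j$, nondecreasing functions $R_j$ and pure functions $\bar R_j$, for $0\le j\le J\le BS$, with the following properties.
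\begin{itemize}
\item $|I_j|\le BS$, and the ends of $I_{j+1}$ are within $B$ of those of $I_j$.
\item $\bar R_{j+1}=\TT\bar R_j$ and $|\a_j|\le B/S$. On $I_j[2S]$ we have $B^{-1}\le\bar\rho_j\le B$ and $|\bar R_j|\le BS$.
\item $|R_j|\le BS$, and $R_j$ is constant on each side of $I_j[2S]$.
\item $|\widehat R_{j+1}-\widehat{\TT R_j}|\le e^{-\sqrt S}$ on $I_j[S]$.
\end{itemize}

Boxes will arise as follows. Choose \emph{units} $\omega_j=\omega_02^{-j}$, shifts with $d_{j+1}=d_j+\log\omega_j$, and a number $a$. Put
\begin{equation}\label{norm}
R_j(u)=a-m(u+d_j)/\omega_j\quad\text{on }I_j[2S],
\end{equation}
extended by constants, and normalize \eqref{fam1} or \eqref{fam2} in the same way. Suppose that Proposition \ref{rec} applies on $d_j+I_j[2S]$ with a value of $\mu$ such that $e^{40\sqrt S}\le\mu\le e^{\sqrt S}\omega_j$. Then the last property holds. Indeed, \eqref{E2} gives it, with error $O(e^{-3\sqrt S})$, for the untruncated functions. The expression in \eqref{leg} is convex in $e^{-v}$ and $N$ is increasing, so the infimum may be restricted to $|v-u|\le S/3$ at a cost $e^{-S/3}$. There, by \eqref{E1}, truncation changes $N$ by $O(e^{\sqrt S-S/2})$. It changes $\widehat R_{j+1}(u)$ by no more.

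Until the end of section \ref{sec:comp}, constants may depend on $B$, but exponents do not. Put
\[
K=S^{100c},\qquad\ka=S^{-1+10c}.
\]
Add density $e^{-K}$ to $R_j$ on $I_j[2S]$. This changes $R_j$, and the error in the recurrence, by $O(Se^{-K})$, which will be immaterial. For $j\ge1$ let $\tilde R_j=\TT R_{j-1}$, with density $\tilde\rho_j$.

Since $k_2\le10Kk_1+e^{-5K}$, on $I_j[3S/2]$ we now have
\begin{equation}\label{floor}
|\log\si_j|\le CK,\qquad\tau_j\le CK\si_j .
\end{equation}
Hence $\tilde\rho_j\ge e^{-2K}$ on $I_j[S]$, and \eqref{floor} also holds for $\tilde\si_j,\tilde\tau_j$ on $I_j[S/2]$. Because $N(v)=\int\widehat R(v+\xi)(k_1+k_1')(\xi)\,d\xi$, we have
\begin{equation}\label{close}
|N_j-\tilde N_j|+|\si_j-\tilde\si_j|+|\tau_j-\tilde\tau_j|\le CSe^{-K}\quad\text{on }I_j[S/2].
\end{equation}
We pass between $R_j$ and $\tilde R_j$ themselves by \eqref{levy}, with $h=e^{-K/2}$.

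\begin{lemma}\label{rare}
Let $H_j=1+\max_{I_j[S/8]}\tilde\si_j$. Then $\sum_{1\le j<J}H_j^{3/2}\le CK^3S^{1.9}$.
\end{lemma}

\begin{proof}
Let $R$ have density $\rho$, fix $v$, and put $a=\tau/\si$. Then $\E[\rho(v+\log Y)\frac{1+Y/a}2]=\si$. By H\"older's inequality,
\[
\E\Bigl[\tfrac{1+Y}2\,\rho(v+\log Y)^{2/3}\Bigr]\le(\si\tau)^{1/3}\Bigl(\E\tfrac{a(1+Y)^3}{2(a+Y)^2}\Bigr)^{1/3}.
\]
Expand in powers of $a+Y$, and use $\E(a+Y)^{-2}=a^{-1}-\E(a+Y)^{-1}$. This gives the identity
\[
\E\tfrac{a(1+Y)^3}{2(a+Y)^2}=1-\tfrac{(1-a)^2}2\,\E\tfrac{Y^2}{(a+Y)^2}.
\]
Also $(\si^{1/3})'=\si^{1/3}(a-1)/3$. So, when $a\le CK$,
\[
(\si\tau)^{1/3}\ge\E\Bigl[\tfrac{1+Y}2\,\rho(v+\log Y)^{2/3}\Bigr]+\tfrac1{CK^2}\bigl((\si^{1/3})'\bigr)_+^2 .
\]

Let $\chi_j=(1-2\operatorname{dist}(\cdot,I_j)/S)_+$ and $Z_j=\int\chi_j\tilde\rho_j^{2/3}=O(S)$. A change of variables gives
\[
Z_{j+1}=\int\chi_{j+1}(v+\log\si_j)\,(\si_j\tau_j)^{1/3}\,dv .
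\]
Using \eqref{floor}, \eqref{close} and the preceding inequality for $\tilde R_j$, we obtain
\[
Z_{j+1}\ge Z_j+\tfrac1{CK^2}\int_{I_j[S/4]}\bigl((\tilde\si_j^{1/3})'\bigr)_+^2\,dv-CK .
\]
Now $\int\tilde\si_j=O(S)$. So if $H_j$ exceeds a large constant, $\tilde\si_j$ rises from $H_j/2$ to $H_j-1$ over a subinterval of $I_j[S/4]$ of length $O(S/H_j)$. The last integral is then at least $H_j^{5/3}/(CS)$. Summing, $\sum_jH_j^{5/3}\le CK^3S^2$. H\"older's inequality finishes the proof.
\end{proof}

\subsection{The recursive inequality}\label{sec:ineq}
For $s>0$ put
\[
\eta(s)=(\sqrt s-1)^2,\quad f(s)=(s-2\sqrt s)\log s+2\sqrt s-2,\quad g(s)=s\,(2\sqrt s-2-\log s),
\]
and define $\Phi(\be)=\sup_{s\ne1}(\be f(s)-g(s))/\eta(s)$. There is an absolute constant $C_0$ such that
\begin{equation}\label{Phi}
\begin{gathered}
\Phi(\be)\le0\quad(0\le\be\le1),\qquad\Phi(\be)\le C_0|\be|\quad(\be\le0),\\
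\Phi(\be)\le\be-1+C_0(\be-1)^2\quad(\be\in\mathbb R).
\end{gathered}
\end{equation}
The first bound holds because $g\ge0$ and
\[
g-f=2(\sqrt s-1)(s-1-\sqrt s\log s)>0\qquad(s\ne1).
\]
The second holds because $f/\eta$ is bounded below. The third follows from $(f/\eta-1)^2\le C(g-f)/\eta$. To check that inequality, note that both sides are of order $\log^2s$ near $s=1$, that both have positive limits at $0$, and that they are of orders $\log^2s$ and $\sqrt s$ at infinity.

A \emph{barrier} for a box is a sequence of $C^2$ functions $\Theta_j(x)\le x$ with the following properties, where $\dot\Theta_j=\Theta_{j+1}-\Theta_j$. At the points $\bar R_j(u)$, $u\in I_j[\sqrt S]$,
\begin{gather}
|\Theta_j|\le BS,\qquad|\Theta_j'|+|\dot\Theta_j|\le B,\qquad|\Theta_j''|+|\dot\Theta_j'|\le B/S,\notag\\
\dot\Theta_j+\bar\rho_j(u)\,\Phi(\Theta_j')\le B/S.\label{sub}
\end{gather}
Moreover, within distance $\sqrt S$ of the ends of $I_j$,
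\begin{equation}\label{side}
R_j\ge\Theta_j(\bar R_j)+S^{1-5c}.
\end{equation}
Given a barrier, define
\[
\EE_j=\int_{I_j}\exp\bigl\{\ka\bigl(\Theta_j(\bar R_j)-\tilde R_j\bigr)\bigr\}\,\bigl(\sqrt{\tilde\rho_j}-\sqrt{\bar\rho_j}\bigr)^2\,du .
\]

\begin{proposition}\label{key}
If $c$ is a sufficiently small absolute constant, then $\EE_j\le C\EE_1+CS\exp(-S^{3c})$ for $1\le j\le J$.
\end{proposition}

\begin{proof}
Call a quantity \emph{tiny} if it is $O(\exp(-S^{3c}))$. We prove that
\begin{equation}\label{onestep}
\EE_{j+1}\le\bigl(1+CS^{-1}+K^CS^{-2}H_j^{3/2}\bigr)\EE_j+\text{tiny},
\end{equation}
with an absolute exponent on $K$. By Lemma \ref{rare} this suffices, once $c$ is so small that $K^{C+3}\le S^{0.1}$.

{\bf (i)} \emph{Conventions.} We drop the index $j$. All the weights below are at most $e^{C\ka S}$, and $\ka S=K^{1/10}$. So cutting the kernels off at $|\xi|=K$ costs a tiny amount, and so do the errors in \eqref{close}. By \eqref{side}, boundary terms are tiny, as is the effect of moving the ends of $I$ by $O(K)$. We suppress all such terms.

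Let $\rho=\tilde\rho$ and $h=(\sqrt\rho-\sqrt{\bar\rho})^2$, and write $\EE_j=\int wh$. Let $w^*(v)$ be the maximum of $w$, and $h^*(v)$ the integral of $h$, over $[v-K,v+K]$. If the $\rho$-mass of this interval is at most $1/\ka$, then $w\asymp w^*$ throughout it. Otherwise $w\asymp w^*$ on its initial segment of mass $1/\ka$. On that segment $\int h\ge1/(4\ka)$, while $h^*=O(S)$. In both cases $w^*h^*\le K\int_{v-K}^{v+K}wh$, so
\begin{equation}\label{star}
\int w^*h^*\,dv\le K^C\EE_j .
\end{equation}
Call a term \emph{negligible} if it is at most $K^CS^{-2}H^{3/2}\EE_j$ in absolute value, and write $\simeq$ for equality up to such terms. By \eqref{star}, an integrand bounded by $K^CS^{-2}H^{3/2}w^*h^*$ is negligible. Note that $\ka,|\a|\le K/S$.

As functions of $v$, put
\[
s=\si/\bar\si,\qquad t=\tau/\bar\tau,\qquad w_0=\exp\{\ka(\Theta(\bar N)-N)\},\qquad\be=\Theta'(\bar N),
\]
and evaluate $\dot\Theta$ at $\bar N$ as well. In parts (ii) and (iii), $N,\si,\tau$ are those of $\tilde R_j$. In part (iv) they are those of $R_j$. We have
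\begin{equation}\label{ode}
s'=(1+\a)(t-s),\qquad(\log(w_0\bar\si))'=\a+\ka\bar\si(\be-s).
\end{equation}
Also $w_0\le Cw^*$ and $s,t\le K^CH$. By the Cauchy--Schwarz inequality, $\eta(s)+\eta(t)\le Ch^*$.

{\bf (ii)} \emph{A lower bound for $\EE_j$.} Let $y=\bar R-\tilde R$ and $y_0=\bar N-N$. Let $\xi$ have density $k_2$. Inside expectations, $y,\rho,\bar\rho,h$ are evaluated at $v+\xi$. Put
\[
\Delta=y(v+\xi)-y_0(v),\qquad d=\sqrt\rho-\sqrt{t(v)\bar\rho},\qquad D=2\bigl(\sqrt{\tau\bar\tau}-\E\sqrt{\rho\bar\rho}\bigr)\ge0 .
\]
Direct computation gives
\[
\E[h]=\bar\tau\eta(t)+D,\qquad\E[d^2]=\sqrt t\,D,\qquad\E[\Delta]=y_0'=\bar\si(1-s).
\]
Since $|y'|=\sqrt h\,(\sqrt\rho+\sqrt{\bar\rho})$, we have $\Delta^2\le K^CHh^*$ for $|\xi|\le K$.

Let $w_1=w_0(1+\ka(\be-1)\bar\si)$ and $\psi=w_1e^{-\ka y_0}$, so that $|\psi'|\le C\ka\psi$. We have $\bar N=\bar R-\ga\bar\rho+O(1/S)$ and $\E[\xi]=1-\ga$. Taylor's formula therefore gives $\E[\psi(u-\xi)]=w(u)e^{-\ka y(u)}(1+O(\ka^2))$. By Fubini's theorem,
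\[
\EE_j\simeq\int w_1\E[e^{\ka\Delta}h]\,dv=\int w_1\bigl\{\bar\tau\eta(t)+D+\E[(e^{\ka\Delta}-1)h]\bigr\}\,dv .
\]

Split $h=h_1-y'$, where $h_1=2\bar\rho(1-\sqrt t)-2\sqrt{\bar\rho}\,d$. Since $\E|h_1|\le K^C\sqrt H$ and $w_1e^{\ka\Delta}\le Cw^*$, in the $h_1$ term we may replace $e^{\ka\Delta}-1$ by $\ka\Delta$. The first part of $h_1$ then contributes $2\ka\bar\si^2(1-s)(1-\sqrt t)$, up to a negligible term. The second contributes at most
\[
C\ka\bigl(\E[\Delta^2]\sqrt t\,D\bigr)^{1/2}\le D/4+C\ka^2\sqrt t\,\E[\Delta^2]
\]
in absolute value, and the last term is negligible.

For the $y'$ term, put $V=\ka^{-1}\E[e^{\ka\Delta}-1-\ka\Delta]$. Then
\[
(e^{\ka y_0}V)'=e^{\ka y_0}\bigl(\E[(e^{\ka\Delta}-1)y']-\ka y_0'^2\bigr).
\]
Multiply by $\psi$ and integrate by parts. Since $|\psi'|e^{\ka y_0}V\le C\ka^2w^*\E[\Delta^2]$, we get
\[
\int w_1\E[(e^{\ka\Delta}-1)y']\,dv\simeq\ka\int w_1y_0'^2\,dv .
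\]
Altogether, up to negligible terms,
\begin{equation}\label{lower}
\EE_j\ge\tfrac12\int w_0D+\int w_0\bar\si\Bigl\{(1+\a)\eta(t)+\ka\bar\si\bigl[(\be-1)\eta(t)-(1-s)^2+2(1-s)(1-\sqrt t)\bigr]\Bigr\}.
\end{equation}

{\bf (iii)} \emph{What $D$ controls.} Differentiating $k_2$ gives $\bar\tau t'=\E[(\rho-t\bar\rho)(e^\xi-2)]$. Because $t\ge e^{-3K}$ and the total mass is $O(S)$, we have $\E[(\rho+t\bar\rho)(e^\xi-2)^2]\le CK^2t$. By the Cauchy--Schwarz inequality,
\[
\bigl((\sqrt t)'\bigr)^2\le CK^2\sqrt t\,D .
\]
By \eqref{ode}, $s(v)$ is the average of $t(v-x)$, with $x$ exponential of rate $1+\a$. Since $N$ increases, $w_0(v)\le2w_0(v-x)$ for $0\le x\le K$. Hence
\begin{equation}\label{diss}
\int w_0(\sqrt s-\sqrt t)^2\le K^C\sqrt H\int w_0D .
\end{equation}
Insert this in \eqref{lower}. The resulting bound involves only $w_0$, $\sqrt s$ and $\sqrt t$. So by \eqref{close} it also holds when these are computed from $R_j$.

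{\bf (iv)} \emph{Evaluation of $\EE_{j+1}$.} Substitute $u=v+\log\si(v)$. Then $\tilde R_{j+1}(u)=N(v)$, and
\begin{gather*}
\tilde\rho_{j+1}\,du=\bar\si s\,dv,\qquad\bar\rho_{j+1}\,du=\bar\si\,s^{\a/(1+\a)}\,(t/s)\,dv,\\
\bar R_{j+1}(u)=\bar N+\bar\si\log s+O(K^2/S).
\end{gather*}
Put $\Psi=(\sqrt s-\sqrt{t/s})^2$ and $G=s-1-\log s$. By \eqref{floor}, $\Psi+G+\log^2s\le K^Ch^*$. Expanding to first order in $\ka$ and $\a$,
\[
\EE_{j+1}\simeq\int w_0\bar\si\Bigl\{\bigl(1+\ka\dot\Theta+\ka\be\bar\si\log s\bigr)\Psi+\a\bigl(t/s-\sqrt t\bigr)\log s\Bigr\}.
\]
By \eqref{ode}, with primes denoting derivatives in $v$,
\[
\Psi=\eta(t)-\frac{G'}{1+\a}=(s+1-2\sqrt t)+(t/s-1),\qquad(t/s-1)\log s=\frac{(\log^2s)'}{2(1+\a)}.
\]
Use the first form of $\Psi$ against $1+\ka\dot\Theta$ and the second against $\log s$, and integrate the derivatives by parts. Those which already carry a factor $\ka$ or $\a$ give negligible terms. We obtain
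\begin{multline}\label{upper}
\EE_{j+1}\simeq\int w_0\bar\si\Bigl\{(1+\ka\dot\Theta)\eta(t)+\a\bigl[G+(1-\sqrt t)\log s\bigr]\\
+\ka\bar\si\bigl[\be(s+1-2\sqrt t)\log s+(\be-s)G\bigr]\Bigr\}.
\end{multline}

{\bf (v)} \emph{Subtraction.} Subtract \eqref{lower} from \eqref{upper}. The leading terms $\eta(t)$ cancel. In the other terms replace $t$ by $s$. The error in the integrand is at most $K^CS^{-1}w_0\sqrt{Hh^*}\,|\sqrt s-\sqrt t|$. By \eqref{diss} and Young's inequality, it is absorbed by $\frac12\int w_0D$ and a negligible term. Now
\[
\eta\log s+G-\eta=f,\qquad\eta-sG+(1-s)^2-2(1-s)(1-\sqrt s)=-g .
\]
So, up to negligible terms,
\[
\EE_{j+1}-\EE_j\le\int w_0\bar\si\Bigl\{\ka\bigl[\dot\Theta\,\eta(s)+\bar\si(\be f(s)-g(s))\bigr]+\a\bigl[s-1-\sqrt s\log s-\eta(s)\bigr]\Bigr\}.
\]
By \eqref{sub} the first bracket is at most $C\eta(s)/S$. The second is $O(\eta(s))$. It remains to bound $S^{-1}\int w_0\eta(s)$.

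If $\ka KH\le1$, then $w\asymp w_0(v)$ on $[v-K,v+K]$. Since $\bar\si\eta(s)\le\int k_1(\xi)h(v+\xi)\,d\xi$, the term is at most $C\EE_j/S$. If $\ka KH>1$, then $S^{-1}\le K^2S^{-2}H$, and the term is negligible. This proves \eqref{onestep}.
\end{proof}

\subsection{Two comparison principles}\label{sec:comp}

\begin{proposition}\label{comp}
Consider a box with a barrier, and let $S$ be large in terms of $B$.

{\bf (1)} Suppose that $\Theta_j(x)=x$ for all $j$, and that $\bar R_0-R_0\le S^{2/3}$ on $I_0[\sqrt S]$. Then $\bar R_j-R_j\le S^{1-9c}$ on $I_j$, for all $j\le J$.

{\bf (2)} Suppose that $\Theta_j(\bar R_j)=\bar R_j$ on intervals $I_j^\circ\subset I_j$ with $|I_j^\circ\cap I_{j+1}^\circ|\ge\sqrt S$. Suppose also that, for some interval $I^*\supset I_0^\circ$, we have $|R_0-\bar R_0|\le\eps\le S^{-4}$ on $I^*[\sqrt S]$, while \eqref{side} holds for $j=0$ on $(I_0\setminus I^*)[\sqrt S]$. Then, for all $j\le J$,
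\[
|R_j-\bar R_j|\le S^3\bigl(\eps+\exp(-S^c)\bigr)
\]
at the points of $I_j^\circ$ whose distance from its ends is at least $1$.
\end{proposition}

\begin{proof}
Let $y_j=\bar R_j-\tilde R_j$. By \eqref{levy} it suffices to bound $y_j$. On a subinterval of $I_j$ where the weight in $\EE_j$ is at least $a$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{var}
\Bigl(\int|y_j'|\Bigr)^2\le CS\EE_j/a .
\end{equation}

{\bf (1)} By \eqref{floor}, $y_1\le S^{2/3}+CK$ on $I_1$. So $\EE_1=O(S)$, and $\EE_j=O(S)$ by Proposition \ref{key}. The function $y_j$ is negative at the ends of $I_j$. If its maximum $Z$ exceeds $1$, then \eqref{var} gives $e^{\ka(Z-1)}\le CS^2$. Hence $Z=O(\ka^{-1}\log S)$.

{\bf (2)} Put $\eps'=\eps+\exp(-S^c)$. On $I^*[\sqrt S/2]$, the functions $N_0,\si_0,\tau_0$ are within $O(\eps')$ of their pure counterparts. On the part of $I_1$ that comes from other $v$, the weight is tiny. So $\EE_1\le CS\eps'^2$, and by Proposition \ref{key} the same holds for all $\EE_j$.

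By \eqref{var}, if $|y_j|\le\frac12$ at one point of $I_j^\circ$, then $y_j$ stays within $CS\eps'$ of that value, $a_j$ say, throughout $I_j^\circ$. At the midpoint $v$ of $I_j^\circ\cap I_{j+1}^\circ$ we then have $N_j=\bar N_j-a_j+O(S\eps')$ and $\si_j=\bar\si_j+O(S\eps')$. Therefore $y_{j+1}=a_j+O(S\eps')$ at the point $v+\log\si_j(v)$ of $I_{j+1}^\circ$. We can start with $a_1=O(\eps')$, and induction gives $|y_j|\le CS^2\eps'$ on $I_j^\circ$.
\end{proof}

In the applications we describe $I_j$ in the original variable, leaving out the shifts $d_j$. Barriers are built from a convex $C^2$ function $\pi_\delta$ with $\pi_\delta(x)=0$ for $x\le0$, $\pi_\delta(x)=x-\delta$ for $x\ge2\delta$, and $\pi_\delta''\le1/\delta$.

\subsection{The first rounds}\label{sec:early}
Let $q_0=\lceil(\log r)^{5/c}\rceil$ and $q_1=\lceil r^{1-c}\rceil$.

\begin{proposition}\label{early}
$|z_{q_1}-\bar z_{q_1}|\le\exp(-\frac12\log^5r)$ wherever $r^{-1}\le\bar z_{q_1}\le r^{-c/2}$.
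\end{proposition}

\begin{proof}
{\bf (i)} Up to round $q_0$ we can afford to lose a large factor in each round. We claim that, for $q\le q_0$,
\[
|z_q(u)-\bar z_q(u)|\le\eps_q\quad\text{if }u\ge A_q-r/2\text{ and }\bar z_q(u)\le\theta_q,
\]
where $\eps_1=\exp(-q_0^2)$, $\eps_{q+1}=Cq\,\eps_q$, $\theta_1=\frac15$ and $\theta_{q+1}=\theta_q\,q_0^{-C/q}$. The case $q=1$ is Lemma \ref{crude}(i).

Assume the claim for $q$, and let $R=n_qz_q$. Consider $v$ such that $\bar z_q(v+3\log q_0)\le\theta_q$ and $\bar z_q(v)\ge C'q\eps_q$, with $C'$ large. The kernels decay exponentially on the left and doubly exponentially on the right, and $|z_q|\le2^q$. So $N(v)$ and $\si(v)$ are within $O(\eps_qn_q)$ of their pure values, and in particular $|\si/\bar\si-1|\le\frac12$. Hence $\TT R=n_q(\bar z_{q+1}+O(\eps_q))$ at $v+\log\si(v)$. By \eqref{E2} and \eqref{levy}, the claim for $q+1$ follows where $3C'q\eps_q\le\bar z_{q+1}\le\theta_{q+1}$. For smaller $\bar z_{q+1}$ it follows from Lemma \ref{crude}(ii) and (iii). At the end, $\eps_{q_0}\le e^{-q_0}$ and $\theta_{q_0}\ge\exp(-C\log^2q_0)=r^{-o(1)}$.

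{\bf (ii)} Next we go from a round $S\in[q_0,q_1]$ to the rounds $q=S+j\le2S$. Take $z_*\in[r^{-C},1]$, and form the box with $R_j=Sz_q/z_*$. Put $x=\bar z_q/z_*$, so that $\bar R_j=Sx$ and $\bar\rho_j=Sx/q\le x$. With $C_1=4(C_0+1)$, let
\begin{gather*}
a_j=\tfrac12e^{-C_1(1-j/S)},\qquad b_j=1/a_j,\qquad I_j=\{a_j/4\le x\le3b_j\},\\
\Theta_j(Sx)=S\bigl[x-\pi_\delta(a_j-x)-\pi_\delta(x-1)-\pi_\delta(x-b_j)\bigr],
\end{gather*}
where $\delta=\min(c/100,a_0/4)$. Lemma \ref{crude}(ii) and (iii) give $-1\le R_j\le CS$ on $I_j[2S]$, and we may take $\mu=2n_q$ in \eqref{norm}. At the ends of $I_j$ we have $\Theta_j\le-a_0S/4$, so \eqref{side} holds. Next,
\[
\dot\Theta_j=-C_1a_j\,\pi_\delta'(a_j-x)-C_1b_j\,\pi_\delta'(x-b_j)+O(1/S).
\]
The slope $\Theta_j'$ equals $1+\pi_\delta'(a_j-x)$ for $x\le a_j$, lies in $[0,1]$ for $a_j\le x\le b_j$, and equals $-\pi_\delta'(x-b_j)$ for $x\ge b_j$. So \eqref{sub} follows from the three bounds in \eqref{Phi}.

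Suppose that $|z_S-\bar z_S|\le\eps\le\exp(-\log^4r)$ for $a_0/8\le x\le1+3\delta$. Take $I^*=\{a_0/4\le x\le1+2\delta\}$ and $I_j^\circ=\{\frac12\le x\le1\}$. To the right of $I^*$, \eqref{side} holds because $R_0$ is monotone and $\Theta_0\le(1+\delta)S$. Proposition \ref{comp}(2) gives $|z_q-\bar z_q|\le S^3(\eps+\exp(-S^c))$ at $x=1-\delta$.

Now let $z_*$ vary. An estimate on $z_-\le\bar z_S\le z_+$ yields one on $8z_-/a_0\le\bar z_q\le(1-4\delta)z_+$. At most $\log_2r$ doublings lead from $q_0$ to $q_1$. Start with $z_+=\theta_{q_0}$, and with $z_-$ a sufficiently large negative power of $r$. The final range contains $[r^{-1},r^{-c/2}]$, and the final error is at most $\exp(C\log^2r-q_0^c)$.
\end{proof}

\subsection{The remaining rounds}\label{sec:late}
From now on $k=r-q$ is the number of rounds left. Define
\[
\nu_k=n_qk/r,\qquad P_k(m)=A_q+q\log(1-m/n_q),\qquad u_k=P_k(\nu_k)=A_q+q\log(q/r),
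\]
with $P_k(m)=-\infty$ for $m\ge n_q$. Thus $P_k$ is the inverse function of \eqref{fam1}. We have
\begin{equation}\label{uk}
\nu_k\asymp k2^k,\qquad u_0=A_r,\qquad u_{k-1}-u_k=k\log2+O(1).
\end{equation}
Bound $P_{k+i}$ by its tangent at $\nu_{k+i}$. For each fixed integer $i$, uniformly in $x>0$, this gives
\begin{equation}\label{tangent}
P_{k+i}(x\nu_k)\le u_k-k\log x-k\psi_1(2^{-i}x)+O(1),\qquad\psi_1(x)=x-1-\log x .
\end{equation}
The part of round $q$ that matters is a neighbourhood of $u_k$, namely
\[
T_k(\theta)=\{u:|r\bar z_q(u)-q|\le\theta S_k\},\qquad S_k=qk/r .
\]

\begin{proposition}\label{late}
There are absolute constants $\theta,\theta'>0$ such that, for $k_0\le k\le r-q_1$:

{\bf (a)} $r(\bar z_q-z_q)\le k^{1-8c}$ on $T_k(2\theta)$;

{\bf (b)} $\log\La_j\le u_k-k\log(j/\nu_k)-\theta'k$ whenever $1+\theta/8\le j/\nu_k\le2-\theta/8$;

{\bf (c)} $r|z_q-\bar z_q|\le1$ on $T_k(\theta/2)$.
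\end{proposition}

\begin{proof}
We use downward induction on $k$. The proof has four steps.

{\bf (i)} \emph{Choice of upper bounds.} Consider the functions \eqref{fam2} with
\[
p=k/2,\qquad m_0=x_0\nu_k/2,\qquad U=u_k-k\log x_0+ak,\qquad\tfrac12\le x_0\le2,\quad|a|\le1 .
\]
The inverse function $\Xi(m)=U-p\log(m/m_0-1)$ satisfies
\[
\Xi(x\nu_k)=u_k-k\log x+k\psi_2(x/x_0)+ak,\qquad\psi_2(x)=\log x-\tfrac12\log(2x-1).
\]
Call $\Xi$ \emph{admissible} if $\Xi\ge P_{k+i}-O(1)$ on $(m_0,\infty)$ for each fixed $i$. Both $\psi_1$ and $\psi_2$ are nonnegative, vanish only at $1$, and tend to infinity at the ends of their domains. So \eqref{tangent} gives two kinds of admissible functions.

First, let $\Xi$ be tangent to $P_k$ at a point whose ordinate is in $T_k(2\theta)$. Then $x_0=1+O(\theta)$ and $a=O(\theta)$. We have $\Xi\ge P_k$ because $\Xi$ is convex and $P_k$ is concave. The cases $i\ne0$ follow from \eqref{tangent} if $\theta$ is small, and we fix such a $\theta$. Second, let $x_0\in[1+\theta/8,2-\theta/8]$ and $a=-2\theta'$, with $\theta'$ small in terms of $\theta$.

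We will prove that, for all these functions,
\begin{equation}\label{goal}
m(u)\le\bar m(u)+\nu_kk^{-8c}\qquad(|u-u_k|\le10k).
\end{equation}
For the first kind, \eqref{goal} at the point of tangency is (a). For the second kind, with $x_0=j/\nu_k$, \eqref{goal} at $u=\Xi(j)+\theta'k$ gives (b).

{\bf (ii)} \emph{Going back.} Fix an integer $Q\ge2$ with $\theta'Q\ge2(4+\log4Q)$. Put $k'=Qk$ if $Qk\le r/3$. Otherwise put $k'=r-q^\circ$, where $q^\circ$ is a constant chosen large in terms of $Q$ and of the constant $C_2=C_2(Q)$ in step (iii). Run \eqref{fam2} backwards $k'-k$ times, and use primes for the resulting objects. At the stage $l\in[k,k']$ of this orbit, by \eqref{uk},
\begin{equation}\label{orbit}
p=l-k/2,\qquad m_0\asymp k2^l,\qquad U=u_l+O(k),
\end{equation}
with constants depending only on $Q$. We claim that, for each fixed $C$,
\begin{equation}\label{start}
m(u)\le(1+k^{-1/2})\,\bar m'(u)\qquad(|u-U'|\le Ck).
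\end{equation}

For a member of \eqref{fam2} and a round $\hat q$ with $n_{\hat q}>m_0$, elementary calculus gives
\[
\min(\Xi-P_{r-\hat q})=U-A_{\hat q}+p\log\tfrac{m_0}{n_{\hat q}}-p\log p-\hat q\log\hat q+(p+\hat q)\log\tfrac{p+\hat q}{1-m_0/n_{\hat q}} .
\]
When both families are iterated once, $p+\hat q$ and $m_0/n_{\hat q}$ are unchanged, and this expression changes by $O(1/p+1/\hat q)$. So admissibility implies that, for each fixed $i$ with $k'+i<r$,
\begin{equation}\label{dom}
\Xi'\ge P_{k'+i}-O(\log k).
\end{equation}

Suppose first that $k'=r-q^\circ$, so that $k\asymp r$ and $m_0'\asymp n2^{-q^\circ}$. If $q^\circ$ is large in terms of $C$, there is a largest $\hat q\ge1$ with $n_{\hat q}(1-1/r)>\bar m'(u)$, and it is bounded. Applying \eqref{dom} at $m=n_{\hat q}(1-1/r)$ gives $u\ge\hat q\log n-O(\log r)$. By Lemma \ref{crude}(iii),
\[
m(u+r^c)\le(1+1/r)\,n_{\hat q+1}\le(1+3/r)\,\bar m'(u).
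\]
A shift by $r^c$ changes $\bar m'$ by a factor $1+O(r^{c-1})$, so \eqref{start} follows.

Suppose next that $k'=Qk$. It suffices to show that $\log\La_j\le\Xi'(j)+O(\log k)$ for $m_0'<j\le Cm_0'$. If $|j/\nu_l-1|\le\theta/5$ for some $l$, then $l=k'+O(1)$, so $k<l\le r/2$. Statement (c) for $l$ gives $\log\La_j\le P_l(j)+O(1)$, and \eqref{dom} applies. For every other $j$, statement (b) for some $l=k'+O(1)$, together with \eqref{uk}, gives
\[
\log\La_j\le u_{k'}-k'\log(j/\nu_{k'})-\theta'Qk+O(1).
\]
On the other hand, $Q\le\nu_{k'}/m_0'\le4Q$, and $\Xi'(\nu_{k'})\ge u_{k'}-O(\log k)$ by \eqref{dom}. Hence
\[
\Xi'(j)\ge u_{k'}-p'\log(j/\nu_{k'})-3k\ge u_{k'}-k'\log(j/\nu_{k'})-(3+\log4Q)k .
\]
By the choice of $Q$, this proves \eqref{start}.

{\bf (iii)} \emph{Going forward.} Form the box along this orbit, from stage $k'$ to stage $k$, with $S=k$, units $m_0/k$, and intervals $[U-C_2k,U+C_2k]$, where $C_2\ge20$. We use Proposition \ref{rec} with $\mu\asymp m_0$. Its conditions on $u$ and $\mu$ hold by \eqref{uk} and \eqref{orbit}, provided that $q^\circ$ and $k_*$ are large.

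Suppose that, at some stage,
\begin{equation}\label{centre}
m(U+O(\log k))\le4m_0 .
\end{equation}
A bounded number of applications of \eqref{forw} and \eqref{back} gives
\[
m(U+C_2k/2)\le m_0/2,\qquad m(U-x)\le20\,m_0\,e^{x/(p+k/3)}\quad(0\le x\le(C_2+2)k),
\]
if $C_2$ is large in terms of $Q$, and $k$ is large in terms of $C_2$. In comparison, $\bar m\ge m_0$ everywhere, $\bar m(U-x)\ge m_0e^{x/p}$, and $p\le3Qk$. So for large $C_2$ we have $m\le\bar m-m_0/2$ near both ends of the interval, and $m=O(m_0)$ on its $2S$-neighbourhood. Thus this stage satisfies the conditions for a box, and \eqref{side} holds with $\Theta(x)=x$. Condition \eqref{sub} holds because $\Phi(1)\le0$.

At the first stage, \eqref{centre} follows from \eqref{start}. If \eqref{centre} holds up to some stage, then Proposition \ref{comp}(1) gives $m\le\bar m+m_0k^{-9c}$ on the interval at that stage. In particular $m(U)\le3m_0$, and \eqref{forw} with $d=2$ gives \eqref{centre} at the next stage. At the last stage we obtain \eqref{goal}.

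{\bf (iv)} \emph{Proof of (c).} Divide the rounds from $q_1$ on into consecutive blocks. The block starting at $q^*$ consists of the rounds $q=q^*+j$, $0\le j\le\lfloor S/2\rfloor$, where $S=S_{r-q^*}$, and its last round starts the next block. We stop at the current round, so (a) and \eqref{goal} are available throughout. Suppose that
\begin{equation}\label{block}
r|z_{q^*}-\bar z_{q^*}|\le\eps\le S^{-4}\quad\text{on }T_{r-q^*}(\vartheta),\qquad\theta/2\le\vartheta\le\theta .
\end{equation}

Form the box with $R_j=rz_q-q^*$. Put $x=r\bar z_q-q$, so that $\bar R_j=x+j$ and $\bar\rho_j=1+x/q$. With $\delta=S^{-2c}$, let
\begin{gather*}
b_j=\tfrac q{q^*}\bigl(\vartheta S-4\delta S-2C_0\delta j\bigr),\qquad I_j=\{|x|\le b_j+3\delta S\},\qquad I_j^\circ=\{|x|\le b_j\},\\
\Theta_j(x+j)=x+j-\delta S\,\pi_\delta\bigl((|x|-b_j)/S\bigr).
\end{gather*}
Since $q\ge r^{1-c}$, we have $k^{1-8c}\le S^{1-6c}$. On $I_j[2S]$, the bound $R_j\ge-CS$ follows from \eqref{goal} for the function tangent at $u_k$. The bound $R_j\le CS$ follows from Lemma \ref{crude}(ii) if $q^*\le r/2$, and from $z_q\le1$ otherwise. So this is a box, with $\mu\asymp\nu_k$.

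The set $I_j[\sqrt S]$ lies in $T_k(2\theta)$, and at the ends of $I_j$ we have $\bar R_j-\Theta_j(\bar R_j)=2S^{1-4c}$. So (a) implies \eqref{side}. Where $\pi_\delta'\ne0$ we have $|x|\ge b_j$, and by the last bound in \eqref{Phi},
\[
\dot\Theta_j+\bar\rho_j\Phi(\Theta_j')\le\delta\pi_\delta'\cdot\Bigl(\frac{db_j}{dj}-\frac{|x|}q+2C_0\delta\Bigr)+O(1/S)\le O(1/S).
\]
Thus Proposition \ref{comp}(2) applies, with $I^*=I_0$. Throughout the block it gives the estimate in \eqref{block}, with $\eps$ replaced by $S^3(\eps+\exp(-S^c))$ and $\vartheta$ replaced by $\vartheta-CS^{-2c}$.

By Proposition \ref{early} we can start with $\vartheta=\theta$ and $\eps=\exp(-2\log^4r)$. Only a bounded number of blocks have $S$ in any given dyadic range. So the total loss in $\vartheta$ is $O(q_1^{-2c}+k_*^{-2c})$, which is below $\theta/2$. There are $O(\log r)$ blocks with $q^*\le r/2$, and during them $\eps\le\exp(-\log^4r)$. Each later complete block reduces $k$ by at least a fifth. So the bound $\eps\le\exp(-\log^3k)$ passes from the start of one block to the start of the next, as long as $k\ge k_*$. This proves (c).
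\end{proof}

\subsection{Completing the proofs}\label{sec:end}
Let $k_*\le k\le r/2$. On $G(2^{k/2})$, Proposition \ref{late}(c) gives $1\le m(u_k)\le2\nu_k$. The first inequality says that $\La_2>e^{u_k}$. By \eqref{total}, the total weight at most doubles at each step. So the second inequality and \eqref{E1} give $\La_2\le e^{u_k+C\nu_k}$. Since $|u_k-A_r|\le Ck^2$ by \eqref{uk},
\begin{equation}\label{tails}
\P\bigl(-Ck^2\le\log\La_2-A_r\le Ck2^k\bigr)\ge1-\exp(-2^{k/40}).
\end{equation}
Thus $\log\La_2-A_r$ is tight. We always have $\log\La_2-A_r\ge-Cr^2$. So \eqref{tails} also shows that $\E[(e^{A_r}/\La_2)^b]\asymp1$ for every $b>0$. By \eqref{out},
\[
\E[L_n^b]=\frac{\Gamma(1+b)\,\E[\La_2^{-b}]}{\E[\Sigma_{n+1}^b]}\asymp\bigl(ne^{A_r}\bigr)^{-b}.
\]
Also $\Sigma_{n+1}/n\to1$ in probability, and $e^{A_r}/\La_2$ is uniformly integrable. So \eqref{out} gives both theorems, with $1/(ne^{A_r})$ in place of $\ell_n$.

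It remains to evaluate $A_r$. We have $q\log\Gamma(1+1/q)=-\ga+\frac{\pi^2}{12q}+O(q^{-2})$. So by \eqref{fam1},
\[
e^{A_r}=\frac{n^r\,2^{-r(r-1)/2}}{(r-1)!\,\prod_{q<r}\Gamma(1+1/q)^q}\asymp r^{1-\pi^2/12}\,\frac{(e^\ga n)^r}{r!\,2^{r(r-1)/2}} .
\]
The last fraction is the $r$-th term of the series $F(e^\ga n)$. The ratio of term $j+1$ to term $j$ is $e^\ga n/((j+1)2^j)$. It is of order $1$ at $j=r$, and it at least halves when $j$ increases by one. So the series is of the order of its $r$-th term, and $ne^{A_r}\asymp1/\ell_n$. This proves Theorems \ref{thmA} and \ref{thmB}.

By Stirling's formula,
\[
A_r=r\log\tfrac{n}{r}+(1+\ga)r-\tfrac{\log2}2\,r(r-1)+\bigl(\tfrac12-\tfrac{\pi^2}{12}\bigr)\log r+O(1).
\]
The derivative of the right side in $r$ is bounded within a bounded distance of the actual $r$. So we may replace $r$ by $\log_2(n/\log n)=r+O(1)$, and Corollary \ref{corC} follows. \qed

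\section{Other questions}
We have not proved that $L_n/\E[L_n]$ converges in distribution, or that $\E[L_n]/\ell_n$ converges. The last rounds depend on the bounded quantity $n/(r2^r)$, so we expect convergence only along subsequences on which that quantity converges. A proof would have to control the transitions between rounds, where our argument gives only a one-sided bound.

The uniform distribution enters through the exponential representation at the start of section 2. It would be interesting to know whether $\ell_n$ is also the correct scale for other smooth input densities.

\begin{thebibliography}{99}

\bibitem{AP} D. Aldous and B. Pittel, The critical beta-splitting random tree I: Heights and related results, \emph{Ann. Appl. Probab.} \textbf{35} (2025), 158--195.

\bibitem{BM} S. Boettcher and S. Mertens, Analysis of the Karmarkar--Karp differencing algorithm, \emph{Eur. Phys. J. B} \textbf{65} (2008), 131--140.

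\bibitem{dB} N. G. de Bruijn, On Mahler's partition problem, \emph{Indag. Math.} \textbf{10} (1948), 210--220.

\bibitem{Daf} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} \textbf{70} (1979), 167--179.

\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, Minimal entropy conditions for Burgers equation, \emph{Quart. Appl. Math.} \textbf{62} (2004), 687--700.

\bibitem{DiP} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} \textbf{28} (1979), 137--188.

\bibitem{GK} D. Gamarnik and E. C. K{\i}z{\i}lda\u{g}, Algorithmic obstructions in the random number partitioning problem, \emph{Ann. Appl. Probab.} \textbf{33} (2023); arXiv:2103.01369.

\bibitem{KK} N. Karmarkar and R. M. Karp, \emph{The differencing method of set partitioning}, Technical Report UCB/CSD 82/113, University of California, Berkeley, 1982.

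\bibitem{KKLO} N. Karmarkar, R. M. Karp, G. S. Lueker and A. M. Odlyzko, Probabilistic analysis of optimum partitioning, \emph{J. Appl. Probab.} \textbf{23} (1986), 626--645.

\bibitem{Lue} G. S. Lueker, A note on the average-case behavior of a simple differencing method for partitioning, \emph{Oper. Res. Lett.} \textbf{6} (1987), 285--287.

\bibitem{Mah} K. Mahler, On a special functional equation, \emph{J. London Math. Soc.} \textbf{15} (1940), 115--123.

\bibitem{Yak} B. Yakir, The differencing algorithm LDM for partitioning: a proof of a conjecture of Karmarkar and Karp, \emph{Math. Oper. Res.} \textbf{21} (1996), 85--99.

\end{thebibliography}

\end{document}
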